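# Wall-crossing for framed objects as an isomorphism, and the cohomological DT/PT correspondence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mozgovoy's wall-crossing formula for objects of framing rank one is an identity in a Grothendieck ring. For oriented 3-Calabi–Yau categories we lift it, in every framing rank, to an isomorphism of vanishing cycle cohomology groups. No purity, symmetry or global potential is assumed. The main step is that every Θ-stratification splits the cohomology of the Donaldson–Thomas sheaf. We deduce a cohomological DT/PT correspondence, in every rank, for every smooth projective Calabi–Yau threefold with $H^1(\mathcal O_X)=0$.

## 1. Introduction

### 1.1. Previous results

Mozgovoy [Mo, Theorems 4.5 and 4.11] considers an abelian category with a framing rank $v$ and stability functions $Z_c=Z-cv$. For objects with $v=1$ he proves the Hall algebra identity
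$$\tilde A_{c,\mu}=\tilde B_\mu\,\tilde A_{c^-,\mu}=\tilde A_{c^+,\mu}\,\tilde B_\mu. \tag{1}$$
Assuming that an integration map exists, he deduces an identity of motivic invariants. The strongest later results that I know are the following.

* **In Grothendieck rings**, the general wall-crossing formula of Kontsevich and Soibelman [KS] is available in any rank. Bu [Bu] proved the required motivic integral identity. Descombes [De, Theorems 1.3 and 1.4] proved the formula for Θ-stratified oriented d-critical stacks, in the Grothendieck rings of monodromic Hodge structures and Nori motives.
* **As an isomorphism**, wall-crossing is known for quivers with potential (Davison–Meinhardt [DM]). There is also a wall-crossing theorem for BPS sheaves on weakly symmetric stacks [BDIKP], but a framed wall is typically not symmetric. For stacks arising from symplectic surfaces, a splitting is obtained from purity in [DHKSV].
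* **The DT/PT correspondence** is the basic geometric example of framed wall-crossing. It is known numerically (Bridgeland [Br], Toda [To1, To2]), including higher rank with coprime rank and degree [To2]. Motivic versions are due to Davison–Ricolfi [DR] locally and Chang [Ch] globally. Pădurariu–Toda [PaT] proved a categorical version for the local quiver models.

A Grothendieck ring forgets extensions and allows cancellation between cohomological degrees. Vanishing cohomology is not pure in general, so identities in such rings do not determine even the Betti numbers.

### 1.2. New results

Write $\varphi_{\mathfrak X}$ for the DT sheaf of an oriented $(-1)$-shifted symplectic stack, and put $H(\mathfrak X)=H^*(\mathfrak X,\varphi_{\mathfrak X})$. All results hold for $\mathbb Q$-vector spaces, for monodromic mixed Hodge structures, and for monodromic Nori motives. Conventions are in §2.

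**Theorem A.** *Let $\mathfrak X$ be an oriented $(-1)$-shifted symplectic stack of finite type with a Θ-stratification. Let $\mathfrak Z_\lambda$ be the centres of the strata, including the semistable locus. Let $p:\mathfrak X\to B$ be any morphism to a separated algebraic space of finite type, and let $p_\lambda:\mathfrak Z_\lambda\to B$ be the induced maps. Then*
$$p_*\varphi_{\mathfrak X}\cong\bigoplus_\lambda p_{\lambda*}\big(\varphi_{\mathfrak Z_\lambda}\otimes\mathbb L^{-\mathrm{Ind}/2}\big).$$
*The restriction map $H(\mathfrak X)\to H(\mathfrak X^{ss})$ is split surjective.*

Next let $\mathcal D$ be a 3-Calabi–Yau category with moduli stack $\mathfrak M$ and orientation data (§2.3). Let $\mathcal A$ be the heart of a bounded t-structure on a full triangulated subcategory. As in [Mo], fix:

* a class map $K_0(\mathcal A)\to\Gamma$, through which the Euler form $\chi$ factors as a form $\langle\,,\rangle$;
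* a framing rank $v:\Gamma\to\mathbb Z$, nonnegative on $\mathcal A$;
* a stability function $Z=-d+ir$ such that $r(E)=0$ implies $v(E)=0$.

Fix $c,\mu\in\mathbb R$. Let $\mathcal W$ be the abelian category consisting of $0$ and the $Z_c$-semistable objects of slope $(d+cv)/r=\mu$. On $\mathcal W$ the $Z_{c\pm\varepsilon}$-slope is $\mu\pm\varepsilon v/r$. Accordingly, *$c^\pm$-semistable* means semistable in $\mathcal W$ for the slope $\pm v/r$. We assume:

**(H1)** The objects of $\mathcal W$ of class $\alpha$ form an open substack $\mathfrak W_\alpha\subset\mathfrak M$ of finite type. Each $\alpha$ is a sum of two classes of objects of $\mathcal W$ in only finitely many ways.

**(H2)** The stack of short exact sequences in $\mathcal W$ with outer terms of classes $\beta,\gamma$ is proper over $\mathfrak W_{\beta+\gamma}$.

Both hold for framed quivers with potential. Given (H1), condition (H2) holds whenever the $\mathfrak W_\alpha$ have good moduli spaces [AHH]. Let $\mathfrak W^\pm_\alpha\subset\mathfrak W_\alpha$ be the $c^\pm$-semistable locus.

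**Theorem B.** *For every $\alpha$, of any framing rank, and for either sign,*
$$H(\mathfrak W_\alpha)\cong\bigoplus H(\mathfrak W^\pm_{\alpha_1})\otimes\dots\otimes H(\mathfrak W^\pm_{\alpha_l})\otimes\mathbb L^{-\frac12\sum_{i<j}\langle\alpha_i,\alpha_j\rangle}.$$
*The sum runs over the decompositions $\alpha=\alpha_1+\dots+\alpha_l$ into classes of nonzero objects of $\mathcal W$ with $\pm v(\alpha_i)/r(\alpha_i)$ strictly decreasing.*

For $v(\alpha)=1$ this is (1) as an isomorphism. Summing over $\beta+\gamma=\alpha$ with $v(\beta)=0$, it reads
$$H(\mathfrak W_\alpha)\cong\bigoplus H(\mathfrak W_\beta)\otimes H(\mathfrak W^-_\gamma)\otimes\mathbb L^{-\langle\beta,\gamma\rangle/2}\cong\bigoplus H(\mathfrak W^+_\gamma)\otimes H(\mathfrak W_\beta)\otimes\mathbb L^{\langle\beta,\gamma\rangle/2}.$$

Finally, let $X$ be a smooth connected polarized projective threefold with $\omega_X\cong\mathcal O_X$ and $H^1(\mathcal O_X)=0$. Fix orientation data, which exist by [JU]. Fix a rank $m\ge1$, a line bundle $\Lambda$, and $\beta\in H^4(X,\mathbb Z)$. Let $\mathfrak N_n$ be the stack of complexes $E$ with $\mathrm{ch}_3(E)=-n$ such that:

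* $\mathcal H^0(E)$ is torsion-free and slope-semistable, of rank $m$, determinant $\Lambda$ and $c_2=\beta$;
* $\mathcal H^1(E)$ has finite length, and the other cohomology sheaves vanish.

Let $\mathfrak I_n\subset\mathfrak N_n$ be the locus of sheaves. Let $\mathfrak P_n\subset\mathfrak N_n$ be the locus of PT objects, those with $\mathrm{Hom}(\mathcal O_x[-1],E)=0$ for all $x\in X$.

**Theorem C.** *(i) For the Hilbert schemes $I_n(X,\beta)$ and the stable pair spaces $P_n(X,\beta)$,*
$$H(I_n(X,\beta))\cong\bigoplus_{k\ge0}H(P_{n-k}(X,\beta))\otimes H(\mathrm{Hilb}^kX).$$

*(ii) In every rank $m$, with no coprimality assumption,*
$$H(\mathfrak I_n)\cong\bigoplus_{k_1,\dots,k_m\ge0}H(\mathfrak P_{n-k_1-\dots-k_m})\otimes\bigotimes_{j=1}^m\Big(H(\mathrm{Hilb}^{k_j}X)\otimes\mathbb L^{(m+1-2j)k_j/2}\Big).$$

In particular, the DT/PT formula holds for Poincaré polynomials, and each cohomology group on the PT side is a direct summand of the corresponding group on the DT side.

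The isomorphisms in Theorem C come from a cancellation argument, and I do not claim that they are canonical. The theorems refine the Hodge and Nori realizations of the motivic identities. They make no assertion in the Grothendieck ring of varieties.

**Sources of ideas.** The proof of Theorem A is modelled on the Atiyah–Bott argument for smooth stacks [AB]. A singular stratum has no Euler class, and we replace it by a sheaf-level form of the torsion argument behind equivariant localization. The essential external input is the integral isomorphism of Kinjo–Park–Safronov and Descombes. The two filtrations in §5 are those used in [Br, ST, To1, To2].

## 2. Conventions and quoted results

Artin stacks are quasi-separated and locally of finite type over $\mathbb C$, with affine stabilizers. Sheaves and immersions refer to classical truncations. All functors are derived.

### 2.1. Coefficients

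For $\mathfrak X$ of finite type, $D(\mathfrak X)$ denotes the category of bounded below complexes with constructible cohomology in one of three theories: sheaves of $\mathbb Q$-vector spaces, monodromic mixed Hodge modules, or monodromic perverse Nori motives [Tu, De]. We use the following standard structure.

* The six operations, with base change, Künneth isomorphisms and $\mathbb A^1$-invariance.
* The perverse t-structure, and a conservative t-exact realization in constructible sheaves that commutes with the operations.
* An invertible object $\mathbb L^{1/2}$ with realization $\mathbb Q[-1]$ and square $\mathbb L=\mathbb Q(-1)[-2]$. We put $A\{N\}=A\otimes\mathbb L^{-N}$.
* First Chern classes, which act as natural transformations $A\to A\{1\}$.

The heart $\mathsf V$ of $D(\mathrm{pt})$ has finite-dimensional Hom spaces and an exact symmetric tensor product. We regard $H(\mathfrak X)$ as a graded object of $\mathsf V$.

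### 2.2. The integral isomorphism

Following [HL], put $\mathrm{Grad}(\mathfrak X)=\mathrm{Map}(B\mathbb G_m,\mathfrak X)$ and $\mathrm{Filt}(\mathfrak X)=\mathrm{Map}(\Theta,\mathfrak X)$, where $\Theta=[\mathbb A^1/\mathbb G_m]$. Restriction to $0$ and to $1$ gives maps $\mathrm{gr}:\mathrm{Filt}\to\mathrm{Grad}$ and $\mathrm{ev}:\mathrm{Filt}\to\mathfrak X$. The projection $\Theta\to B\mathbb G_m$ gives a section $\sigma$ of $\mathrm{gr}$.

An oriented $(-1)$-shifted symplectic stack $\mathfrak X$ carries a self-dual perverse object $\varphi_{\mathfrak X}$, compatible with open restriction [BBBJ, De]. The stack $\mathrm{Grad}(\mathfrak X)$ inherits a symplectic form and an orientation, and
$$\mathrm{gr}_*\mathrm{ev}^!\varphi_{\mathfrak X}\cong\varphi_{\mathrm{Grad}(\mathfrak X)}\otimes\mathbb L^{-\mathrm{Ind}/2}. \tag{2}$$
Here $\mathrm{Ind}$ is the virtual relative dimension of $\mathrm{gr}$, a locally constant function. For sheaves this is [KPS, Theorem B]. In all three theories it is the Verdier dual of [De, Theorem 1.2].

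### 2.3. Moduli of objects

Let $\mathfrak M$ be the moduli stack of objects attached to a finite type dg category with a 3-Calabi–Yau structure, and let $\mathcal D$ be the category of objects it parametrizes. The following facts can be found in [KPS, De].

The stack $\mathfrak M$ is $(-1)$-shifted symplectic, with tangent complex $\mathrm{RHom}(E,E)[1]$. The objects without negative self-extensions form an open Artin substack $\mathfrak M^\circ$ with affine diagonal.

Graded objects with two fixed consecutive weights form an open copy of $\mathfrak M\times\mathfrak M$ in $\mathrm{Grad}(\mathfrak M)$, with the product symplectic form. Over it, $\mathrm{Filt}(\mathfrak M)$ is the stack of exact triangles $E'\to E\to E''$, with $\mathrm{gr}=(E',E'')$ and $\mathrm{ev}=E$.

*Orientation data* means an orientation of $\mathfrak M$ inducing the product orientation on this copy, up to isomorphism. The DT sheaf there is then $\varphi\boxtimes\varphi$, by Thom–Sebastiani. Orientation data exist for quivers with potential [KPS] and for $D^b\mathrm{Coh}(X)$ [JU]. We do not need "strong" orientation data.

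### 2.4. Local structure

We use the main theorem of [AHR]. Let $x\in\mathfrak X(\mathbb C)$ and let $G\subset\mathrm{Aut}(x)$ be a reductive subgroup. Then there are an affine $G$-scheme $Y$, a fixed point $y$, and a smooth map $([Y/G],y)\to(\mathfrak X,x)$ inducing the given inclusion of stabilizers.

## 3. The splitting theorem

Let $\mathfrak X$ be any stack of finite type. A *stratum* is given by an open substack $\mathfrak Z\subset\mathrm{Grad}(\mathfrak X)$ such that $\mathrm{ev}$ restricts to a closed immersion
$$i:\mathfrak S=\mathrm{gr}^{-1}(\mathfrak Z)\to\mathfrak X.$$
Every closed Θ-stratum is of this form. Let $j:\mathfrak U\to\mathfrak X$ be the open complement. Write $\pi=\mathrm{gr}:\mathfrak S\to\mathfrak Z$ and $\tau=i\sigma:\mathfrak Z\to\mathfrak X$.

**Theorem 3.1.** *Let $F\in D(\mathfrak X)$ be bounded. Suppose that $P=\pi_*i^!F$ is a shift of a perverse object on each connected component of $\mathfrak Z$. Then, for every $p:\mathfrak X\to B$ as in Theorem A, the map $p_*i_*i^!F\to p_*F$ has a canonical left inverse, and*
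$$p_*F\cong(p\tau)_*P\oplus(pj)_*j^*F.$$

Some hypothesis on $P$ is necessary. For $\mathfrak X=\Theta$, $\mathfrak S=B\mathbb G_m$ and $F=j_!\mathbb Q$, we have $H^*(\mathfrak X,F)=0$ but $H^*(\mathfrak U,F)=\mathbb Q$.

### 3.1. Contraction

The first lemma is a form of the well-known contraction principle (compare [DG]).

**Lemma 3.2.** *For $A\in D(\mathfrak S)$, the restriction map $c_A:\pi_*A\to\pi_*\sigma_*\sigma^*A=\sigma^*A$ is an isomorphism. Moreover $pi=p\tau\pi$.*

*Proof.* Scaling the coordinate of $\Theta$ gives $h:\mathbb A^1\times\mathfrak S\to\mathfrak S$. Let $\mathrm{pr}$ denote projection along $\mathbb A^1$. Up to 2-isomorphism,
$$h_1=\mathrm{id},\quad h_0=\sigma\pi,\quad \pi h=\pi\,\mathrm{pr},\quad h(\mathrm{id}\times\sigma)=\sigma\,\mathrm{pr},\quad h|_{\mathbb G_m\times\mathfrak S}=\mathrm{pr}.$$
The maps $pih$ and $pi\,\mathrm{pr}$ agree on $\mathbb G_m\times\mathfrak S$, hence everywhere, since $B$ is separated. Restricting to $0$ gives $pi=p\tau\pi$.

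Let $b_t:\mathrm{pr}_*h^*A\to h_t^*A$ be restriction to $t\in\{0,1\}$, and let $k:\mathbb G_m\to\mathbb A^1$ be the inclusion. The fibre of $b_0$ is $\mathrm{pr}_*(k_!\mathbb Q\boxtimes A)$, which vanishes by $\mathbb A^1$-invariance. So $b_0$ is an isomorphism.

Consider the pullback map $\pi_*A\to\pi_*h_*h^*A=\pi_*\mathrm{pr}_*h^*A$. Its composite with $\pi_*b_1$ is an isomorphism. Its composite with the isomorphism $\pi_*b_0$ is pullback along $\sigma\pi$, which factors through $c_A$. Hence $c_A$ has a left inverse.

Each $\sigma^*b_t$ factors as
$$\sigma^*\mathrm{pr}_*h^*A\to\mathrm{pr}_*\mathrm{pr}^*\sigma^*A\to\sigma^*A.$$
The first arrow is base change and does not depend on $t$. The second is an isomorphism. Since $\sigma^*b_0$ is an isomorphism, so is $\sigma^*b_1$. Thus $g=b_1b_0^{-1}:\pi^*\sigma^*A\to A$ becomes an isomorphism under $\sigma^*$.

By naturality, $c_A\circ\pi_*g=\sigma^*g\circ c_{\pi^*\sigma^*A}$. The map $c_{\pi^*\sigma^*A}$ has a right inverse, given by the unit of adjunction. Hence $c_A$ has a right inverse too. ∎

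### 3.2. A free module and a torsion module

The group structure of $B\mathbb G_m$ gives an action $a:B\mathbb G_m\times\mathfrak Z\to\mathfrak Z$. Let $q:B\mathbb G_m\times\mathfrak Z\to\mathfrak Z$ be the projection, and let $e:\mathfrak Z\to B\mathbb G_m\times\mathfrak Z$ be given by the base point. Then $ae=qe=\mathrm{id}$. For $z\in\mathfrak Z(\mathbb C)$, the restriction of $\tau a$ to $B\mathbb G_m\times\{z\}$ is the graded point $z:B\mathbb G_m\to\mathfrak X$ itself.

Define the exact functor
$$T=q_*a^*:D(\mathfrak Z)\to D(\mathfrak Z).$$
Restriction along $e$ gives a natural map $\epsilon:TA\to A$. The first Chern class of the tautological bundle on $B\mathbb G_m$ gives a natural map $u:TA\to TA\{1\}$.

**Lemma 3.3.** *For $P$ as in Theorem 3.1, the map $u:TP\to TP\{1\}$ has a canonical left inverse $\rho$.*

*Proof.* We may work on one component and assume that $P$ is perverse. Since $e$ is a $\mathbb G_m$-torsor, $e^*[1]$ is t-exact and conservative.

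It is also fully faithful on perverse objects. Indeed, for perverse $A,A'$, apply $\mathrm{Hom}(A,-)$ to the Gysin triangle $A'(-1)[-2]\to A'\to e_*e^*A'$ and use the vanishing of negative Ext groups.

Hence $e^*a^*P=P=e^*q^*P$ lifts uniquely to an isomorphism $a^*P\cong q^*P$. So $TP\cong q_*q^*P$, compatibly with $u$. Since $H^*(B\mathbb G_m)=\mathbb Q[u]$, the unit of adjunction and $u$ together give an isomorphism $P\{1\}\oplus TP\to TP\{1\}$. Let $\rho$ be the projection to the second summand. ∎

**Lemma 3.4.** *Put $K=\tau^*j_*j^*F$. Then $TK$ is bounded.*

*Proof.* It suffices to treat the realization, using the ordinary t-structure. Put $F'=j_*j^*F$, and choose $b$ with $\mathcal H^n(F')=0$ for $n>b$.

In any bounded range of degrees, $q_*$ can be computed with $\mathbb P^N$ in place of $B\mathbb G_m$, for $N\gg0$. By proper base change, the stalk of $\mathcal H^n(TK)$ at $z\in\mathfrak Z(\mathbb C)$ is therefore
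$$M^n=H^n(B\mathbb G_m,z^*F').$$
Let $x=\tau(z)$. The Gysin sequence
$$\mathcal H^{n+1}(F')_x\to M^n\xrightarrow{u}M^{n+2}$$
shows that $u$ is injective on $M^n$ for all $n\ge b$. We will show that $u$ is nilpotent on $M^*$. Then $M^n=0$ for $n\ge b$. Since $b$ does not depend on $z$, this proves the lemma.

The point $z$ is a cocharacter $\mathbb G_m\to\mathrm{Aut}(x)$. Apply §2.4 to its image, and let $\mathbb G_m$ act through the cocharacter. We get a smooth map $f:[Y/\mathbb G_m]\to\mathfrak X$ and a fixed point $y$ such that $f$ restricts to $z$ on $[y/\mathbb G_m]$.

The map $f$ induces $Y^{\mathbb G_m}\to\mathrm{Grad}(\mathfrak X)$. Delete from $Y$ the closed invariant set of fixed points that do not map to $\mathfrak Z$. The point $y$ remains, and now $f$ sends every fixed point into $\mathfrak S$.

Thus the preimage $V\subset Y$ of $\mathfrak U$ has no fixed points. Its stabilizers are finite, so $u^N=0$ in $H^{2N}_{\mathbb G_m}(V,\mathbb Q)$ for some $N$.

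By smooth base change, $f^*F'$ is a direct image from the open substack $[V/\mathbb G_m]$. Morphisms between such direct images are determined by their restrictions to $[V/\mathbb G_m]$. Hence $u^N$ acts as zero on $f^*F'$, so on $z^*F'$, and so on $M^*$. ∎

### 3.3. Proof of Theorem 3.1

Apply $\tau^*$ to the triangle $i_*i^!F\to F\to j_*j^*F$. By Lemma 3.2 we obtain a triangle
$$P\xrightarrow{\kappa}G\to K,\qquad G=\tau^*F.$$
By Lemma 3.4, for $N\gg0$ the complexes $TK\{N\}$ and $TK\{N\}[-1]$ lie in perverse degrees strictly below those of $P$. They therefore have no nonzero maps to $P$. So there is a unique $w_N:TG\{N\}\to P$ with
$$w_N\circ T\kappa\{N\}=\epsilon\circ\rho^N.$$
Uniqueness gives $w_{N+1}u=w_N$. Hence $w=w_Nu^N:TG\to P$ is independent of $N$. Since $u$ is natural,
$$w\circ T\kappa=\epsilon\,\rho^Nu^N=\epsilon. \tag{3}$$

Put $p'=p\tau$. The maps $p'a$ and $p'q$ to the algebraic space $B$ agree on the smooth cover $e$, so they are equal. Pullback along $a$ therefore gives a natural map
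$$\eta:p'_*A\to p'_*a_*a^*A=p'_*TA.$$
It satisfies $p'_*\epsilon\circ\eta=\mathrm{id}$, because $ae=\mathrm{id}$. By (3),
$$(p'_*w\circ\eta)\circ p'_*\kappa=p'_*(w\circ T\kappa)\circ\eta=\mathrm{id}.$$

Finally, restriction along $\tau$ gives a commutative square
$$\begin{array}{ccc}p_*i_*i^!F&\longrightarrow&p_*F\\ \downarrow&&\downarrow\\ p'_*P&\xrightarrow{\ p'_*\kappa\ }&p'_*G.\end{array}$$
The left arrow is an isomorphism by Lemma 3.2, and the bottom arrow has a left inverse. So the top arrow has a left inverse, and the localization triangle splits. ∎

**Proof of Theorem A.** There are finitely many strata. Take the maximal one, which is closed, and put $F=\varphi_{\mathfrak X}$. By (2), the hypothesis of Theorem 3.1 holds with $P=\varphi_{\mathfrak Z}\otimes\mathbb L^{-\mathrm{Ind}/2}$. Split off this term and repeat on the open complement. At each step, the restriction map to the complement is split surjective. ∎

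## 4. Wall-crossing in any framing rank

For open substacks $\mathfrak T,\mathfrak F\subset\mathfrak M^\circ$, let $\mathfrak T*\mathfrak F$ be the stack of triangles $E'\to E\to E''$ with $E'\in\mathfrak T$ and $E''\in\mathfrak F$.

**Proposition 4.1.** *Let $\mathfrak X,\mathfrak T,\mathfrak F\subset\mathfrak M^\circ$ be open and of finite type. Suppose that $\chi(E',E'')$ has the constant value $\chi$ on $\mathfrak T\times\mathfrak F$. Suppose that taking the middle term defines a closed immersion $\mathfrak T*\mathfrak F\to\mathfrak X$, with complement $\mathfrak U$. Then*
$$H(\mathfrak X)\cong H(\mathfrak U)\oplus\big(H(\mathfrak T)\otimes H(\mathfrak F)\otimes\mathbb L^{-\chi/2}\big).$$

*Proof.* By §2.3, $\mathfrak Z=\mathfrak T\times\mathfrak F$ is open in $\mathrm{Grad}(\mathfrak X)$, and its preimage in $\mathrm{Filt}(\mathfrak X)$ is $\mathfrak T*\mathfrak F$. So it defines a stratum.

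At a split triangle the relative tangent complex of $\mathrm{gr}$ is $\mathrm{RHom}(E'',E')[1]$. Its rank is $-\chi(E'',E')=\chi$, by Serre duality. Thus (2) gives $P=(\varphi_{\mathfrak T}\boxtimes\varphi_{\mathfrak F})\otimes\mathbb L^{-\chi/2}$. Apply Theorem 3.1 with $B$ a point, and then the Künneth formula. ∎

**Proof of Theorem B.** Fix a sign and put $s=\pm v/r$. Subobjects are taken in $\mathcal W$.

Recall that a nonzero $E$ has a unique nonzero subobject $E'$ maximizing $(s,r)$ lexicographically, its maximal destabilizing subobject. The maximum exists by (H1). This subobject is characterized by two properties: $E'$ is semistable, and all nonzero subobjects of $E/E'$ have slope less than $s(E')$. In particular $\mathrm{Hom}(E',E/E')=0$. Write $\beta(E)$ for the class of $E'$.

Fix $\alpha\neq 0$. Choose a total order on the finite set of classes of nonzero subobjects of objects of class $\alpha$, refining the lexicographic preorder by $(s,r)$. Then $\beta(E)$ is the largest class of a nonzero subobject of $E$. So the locus
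$$\mathfrak W_\alpha^{\le\beta}=\{E:\beta(E)\le\beta\}$$
is the complement of the images of $\mathfrak W_{\beta'}*\mathfrak W_{\alpha-\beta'}$ for $\beta'>\beta$. It is open by (H2). In particular, $\mathfrak W^\pm_\alpha=\mathfrak W_\alpha^{\le\alpha}$ is open. So is $\mathfrak W_\alpha(t)=\{E:s(\beta(E))<t\}$ for $t\in\mathbb R\cup\{\infty\}$. Let $\mathfrak W_0(t)$ be the point representing the zero object.

By the characterization above, the preimage of $\mathfrak W^{\le\beta}_\alpha$ in $\mathfrak W_\beta*\mathfrak W_{\alpha-\beta}$ is
$$\mathfrak W^\pm_\beta*\mathfrak W_{\alpha-\beta}(s(\beta)).$$
Its map to $\mathfrak W^{\le\beta}_\alpha$ is representable, and it is proper by (H2). Each nonempty fibre is a single point with tangent space $\mathrm{Hom}(E',E/E')=0$. Hence this map is a closed immersion, with image $\{\beta(E)=\beta\}$.

Apply Proposition 4.1 successively, in decreasing order of $\beta$. This gives
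$$H(\mathfrak W_\alpha(t))\cong\bigoplus_{s(\beta)<t}H(\mathfrak W^\pm_\beta)\otimes H\big(\mathfrak W_{\alpha-\beta}(s(\beta))\big)\otimes\mathbb L^{-\langle\beta,\alpha-\beta\rangle/2}.$$
Start with $t=\infty$ and substitute this formula repeatedly into its second factor. The process terminates by (H1) and yields Theorem B. ∎

## 5. The cohomological DT/PT correspondence

### 5.1. The stack on the wall

**Lemma 5.1.** *The stack $\mathfrak N_n$ is open in $\mathfrak M^\circ$, of finite type, and empty for $n\ll0$.*

*Proof.* Its objects have no negative self-extensions, because $\mathrm{Hom}(\mathcal H^1E,\mathcal H^0E)=0$.

*The shape of the complex is an open condition.* For $E\in D^b\mathrm{Coh}(X)$ put $D_i=\{x:H^i(E\otimes^Lk(x))\ne0\}$. Consider the conditions
$$D_i=\emptyset\ \text{ for }i\notin[-2,1],\qquad D_{-2}\cup D_1\text{ is finite},\qquad\dim D_{-1}\le1. \tag{4}$$
They are open in families, by semicontinuity and the properness of $X$. We claim that (4) holds if and only if $\mathcal H^0E$ is torsion-free, $\mathcal H^1E$ has finite length, and the other cohomology sheaves vanish.

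A torsion-free sheaf on $X$ has projective dimension at most 2. It has projective dimension at most 1 outside a finite set, and it is locally free outside a curve. This proves "if".

Conversely, assume (4). Outside $D_{-2}\cup D_1$, the complex $E$ is locally a map of free modules in degrees $-1,0$ that is fibrewise injective outside a curve. So there it is a torsion-free sheaf. Hence $\mathcal H^{-2}E$, $\mathcal H^{-1}E$, $\mathcal H^1E$ and the torsion of $\mathcal H^0E$ have finite length.

Near any closed point $x$, the complex $E$ consists of free modules in degrees $\ge-2$. As $\mathcal O_{X,x}$ has depth 3, the local cohomology $H^i_x(E)$ vanishes for $i\le0$. This forces $\mathcal H^{-2}E$, $\mathcal H^{-1}E$ and the torsion of $\mathcal H^0E$ to vanish in turn. The claim follows.

*The remaining conditions are open.* The rank and the Chern classes are locally constant. So is the determinant, since $H^1(\mathcal O_X)=0$.

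Consider a family $E$ satisfying (4). Stratify the base so that $\mathcal H^1E$ is flat on each piece. On each piece, $\tau^{\le0}E$ is a flat family with fibres $\mathcal H^0(E_t)$. So the locus where $\mathcal H^0(E_t)$ is slope-semistable is constructible.

To see that this locus is stable under generization, let the base be a discrete valuation ring with uniformizer $\varpi$. The triangle $E\xrightarrow{\varpi}E\to E_0$ shows that $\mathcal H^0E$ is flat, and that its special fibre has finite colength in $\mathcal H^0(E_0)$. If $\mathcal H^0(E_0)$ is slope-semistable, then so is this special fibre, and hence so is the generic fibre. Thus the locus is open.

*Boundedness.* By Maruyama's theorem (see [La, Theorem 4.4]), slope-semistable torsion-free sheaves with fixed $\mathrm{ch}_{\le2}$ and with $\mathrm{ch}_3$ bounded below form a bounded family. So $\mathfrak I_n$ is of finite type, and empty for $n\ll0$.

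Each $E\in\mathfrak N_n$ is an extension of $Q[-1]$, with $Q$ of some length $k$, by a sheaf in $\mathfrak I_{n-k}$. Only finitely many $k$ occur, and for each $k$ these extensions form a bounded family. ∎

### 5.2. Two stratifications

Let $\mathfrak Q_k\subset\mathfrak M^\circ$ be the open substack of objects $Q[-1]$ with $Q$ a sheaf of length $k$. For $E\in\mathfrak N_n$, with derived dual $E^\vee$, put
$$\ell^+(E)=\operatorname{length}\mathcal H^1(E),\qquad \ell^-(E)=\operatorname{length}\mathcal H^2(E^\vee).$$
By (4), these are the top possible cohomology sheaves of $E$ and $E^\vee$. They are supported on $D_1$ and $D_{-2}$ respectively. Clearly $\mathfrak I_n=\{\ell^+=0\}$. Also $\mathfrak P_n=\{\ell^-=0\}$, because
$$\mathrm{Hom}(\mathcal O_x[-1],E)\cong H^{-2}(E\otimes^Lk(x))\cong(\mathcal H^2(E^\vee)\otimes k(x))^*.$$

**Lemma 5.2.** *The loci $\{\ell^\pm\le k\}\subset\mathfrak N_n$ are open. The maps*
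$$\mathfrak I_{n-k}*\mathfrak Q_k\to\{\ell^+\le k\},\qquad \mathfrak Q_k*\mathfrak P_{n-k}\to\{\ell^-\le k\}$$
*are closed immersions, with images $\{\ell^+=k\}$ and $\{\ell^-=k\}$.*

*Proof.* Let $E$ be a family over a scheme $S$. The top cohomology sheaves $R^+=\mathcal H^1(E)$ and $R^-=\mathcal H^2(E^\vee)$ commute with arbitrary base change, and their supports are finite over $S$. Their direct images on $S$ are therefore coherent, commute with base change, and have fibre dimensions $\ell^\pm$.

So $\{\ell^\pm\le k\}$ is open. Inside it, the condition "$R^\pm$ is flat of length $k$" is represented by a closed subscheme, defined by a Fitting ideal. It remains to identify these two subfunctors with the two stacks of triangles.

*The first stack.* A triangle $E'\to E\to Q[-1]$ in $(\mathfrak I_{n-k}*\mathfrak Q_k)(S)$ has $E'\in D^{\le0}$. It is therefore uniquely isomorphic to the truncation triangle, and $R^+=Q$ is flat.

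Conversely, suppose that $R^+$ is flat of length $k$. Then $\tau^{\le0}E\to E\to R^+[-1]$ is a triangle of perfect complexes, and it restricts to the truncation triangle on each fibre. So it lies in $(\mathfrak I_{n-k}*\mathfrak Q_k)(S)$.

*The second stack.* The functor $Q\mapsto Q^D=Q^\vee[3]$ is a duality on flat families of sheaves of length $k$. A triangle $Q[-1]\to E\to E''$ in $(\mathfrak Q_k*\mathfrak P_{n-k})(S)$ dualizes to
$$(E'')^\vee\to E^\vee\to Q^D[-2],\qquad (E'')^\vee\in D^{\le1}.$$
This is uniquely isomorphic to the truncation triangle of $E^\vee$, and $R^-=Q^D$ is flat.

Conversely, suppose that $R^-$ is flat of length $k$. Dualizing the truncation triangle gives $(R^-)^D[-1]\to E\to E''$ with $(E'')^\vee\in D^{\le1}$. Each fibre $E''_t$ has Tor-amplitude in $[-1,1]$ and agrees with $E_t$ outside a finite set. So it satisfies (4), its $\mathcal H^0$ is slope-semistable, and it lies in $\mathfrak P_{n-k}$. ∎

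For $E$ of rank $m$ and $Q$ of length $k$, we have $\chi(E,Q[-1])=-mk$ and $\chi(Q[-1],E)=mk$. Applying Proposition 4.1 repeatedly to each of the two stratifications gives
$$\bigoplus_k H(\mathfrak I_{n-k})\otimes H(\mathfrak Q_k)\otimes\mathbb L^{mk/2}\;\cong\;H(\mathfrak N_n)\;\cong\;\bigoplus_k H(\mathfrak Q_k)\otimes H(\mathfrak P_{n-k})\otimes\mathbb L^{-mk/2}. \tag{5}$$

### 5.3. Cancellation and proof of Theorem C

Let $K^\oplus(\mathsf V)$ be the *split* Grothendieck ring, whose only relations are $[V\oplus V']=[V]+[V']$. The category $\mathsf V$ is abelian with finite-dimensional Hom spaces, so it is Krull–Schmidt. Hence $K^\oplus(\mathsf V)$ is free on the indecomposable objects.

Put $\mathcal R=K^\oplus(\mathsf V)((t))$. For a bounded below graded object $V$, put $[V]=\sum_i[V^i]t^i\in\mathcal R$. This assignment is multiplicative, and
$$[V]=[V']\iff V\cong V'. \tag{6}$$
We write $\mathbb L^{1/2}$ also for its class, a unit of $t$-degree one.

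In the commutative ring $\mathcal R((y^{1/6}))$ define
$$\mathsf I=\sum_n[H(\mathfrak I_n)]y^n,\qquad\mathsf P=\sum_n[H(\mathfrak P_n)]y^n,\qquad\mathsf Q(y)=\sum_{k\ge0}[H(\mathfrak Q_k)]y^k.$$
These are well defined by Lemma 5.1. The series $\mathsf Q$ has constant term 1, so it is invertible. Thus (5) gives
$$\mathsf I=\mathsf P\cdot\frac{\mathsf Q(\mathbb L^{-m/2}y)}{\mathsf Q(\mathbb L^{m/2}y)}. \tag{7}$$

*Rank one.* Take $m=1$ and $\Lambda=\mathcal O_X$. For $E\in\mathfrak N_n$, the sheaf $\mathcal H^0E$ is the ideal of a subscheme of dimension at most one. Since $\mathrm{Ext}^i(\mathcal H^1E,\mathcal O_X)=0$ for $i=1,2$, the inclusion of this ideal extends uniquely to $E\to\mathcal O_X$.

Hence $E\cong[\mathcal O_X\to F]$, where $\dim F\le1$, the cokernel has finite length, and $\chi(F)=n$. Moreover $\mathrm{Hom}(\mathcal O_x,F)=\mathrm{Hom}(\mathcal O_x[-1],E)$. So the points of $\mathfrak I_n$ are ideal sheaves, and the points of $\mathfrak P_n$ are stable pairs.

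The schemes $I_n(X,\beta)$ and $P_n(X,\beta)$ are the moduli spaces of these simple objects ([MNOP], [PT, Theorem 2.7]), and they carry universal families. Therefore
$$\mathfrak I_n\cong I_n(X,\beta)\times B\mathbb G_m,\qquad\mathfrak P_n\cong P_n(X,\beta)\times B\mathbb G_m.$$

Give each of these schemes $M$ the d-critical structure and orientation pulled back along $e:M\to M\times B\mathbb G_m$. These define the groups $H(M)$ in Theorem C. By the construction of $\varphi$ on stacks, $e^*\varphi_{M\times B\mathbb G_m}\cong\varphi_M\otimes\mathbb L^{1/2}$. By the full faithfulness shown in Lemma 3.3, $\varphi_{M\times B\mathbb G_m}$ is the pullback of this object. Hence
$$[H(M\times B\mathbb G_m)]=[H(M)]\cdot\frac{\mathbb L^{1/2}}{1-\mathbb L}.$$
The last factor is a unit of $\mathcal R$. So in rank one, (7) also holds with the schemes in place of the stacks.

For $\beta=0$ we have $I_n(X,0)=\mathrm{Hilb}^nX$. The only stable pair is $\mathcal O_X\to0$, and its moduli space is a reduced point. So (7) gives
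$$\mathsf H(y):=\sum_{k\ge0}[H(\mathrm{Hilb}^kX)]y^k=\frac{\mathsf Q(\mathbb L^{-1/2}y)}{\mathsf Q(\mathbb L^{1/2}y)}. \tag{8}$$
Substitute (8) into the rank one case of (7), for arbitrary $\beta$. Comparing coefficients of $y^n$ and using (6) proves (i).

*Any rank.* By (8), the following product telescopes:
$$\prod_{j=1}^m\mathsf H\big(\mathbb L^{(m+1-2j)/2}y\big)=\frac{\mathsf Q(\mathbb L^{-m/2}y)}{\mathsf Q(\mathbb L^{m/2}y)}.$$
Substitute this into (7), compare coefficients, and use (6). This proves (ii). ∎
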